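\documentclass[10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\one}{\mathbf 1}
\newcommand{\On}{\mathrm O(n)}

\begin{document}

\title{The Scaling Limit of Discretely Holomorphic Parafermions\\ in Unitary Integrable Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lattice parafermions satisfy only half of the Cauchy--Riemann equations. We prove that the other half is restored in the scaling limit for a general class of models: the trigonometric, crossing-symmetric solutions of the Yang--Baxter equation in a unitary braided category which do not degenerate in the physical strip. In a suitable infinite-volume state, the parafermionic correlation functions of every order converge, at a power rate, to holomorphic and scale-covariant functions, and the limiting two-point function is non-zero. The conformal spin can be read off from the linear lattice equation. Examples include the height versions of the $C_2^{(1)}$ model and of the square-lattice $\On$ model on the branches with predicted central charge $\frac32-\frac{6}{h(h\pm1)}$.
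\end{abstract}

\section{Introduction}

Many conformal field theories contain holomorphic fields of fractional spin. Their natural counterparts in a lattice model are observables $F$, defined on the edges of a rhombic lattice, which satisfy
\begin{equation}\label{holo}
\sum_{e\in\mathcal P}F(e)\,\delta z_e=0
\end{equation}
around each plaquette $\mathcal P$. Such discretely holomorphic parafermions were found in the Potts and $\mathbb Z_N$ models \cite{RC,Sm,RaC}. Ikhlef and Cardy \cite{IC} constructed them in the $\On$ and $C_2^{(1)}$ loop models and observed that \eqref{holo} selects integrable weights, with a spectral parameter linear in the angle of the rhombus. They proposed these observables as lattice versions of holomorphic conformal fields. Cardy \cite{Ca} raised the question of a general result connecting discrete holomorphicity, integrability and conformal field theory.

Much is now known about the algebraic side. Equation \eqref{holo} implies the Yang--Baxter equation in these loop models \cite{AB}. It is the conservation law of a non-local current \cite{BF,IWWZ}, and it can be formulated in any braided tensor category \cite{Fe}. The analytic difficulty is that \eqref{holo} gives one equation per plaquette for two unknowns. By itself it implies neither that $F$ has a scaling limit, nor that the two families of edges have the same limit.

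In the Ising model a second set of equations is available, and convergence was proved in \cite{Sm,CS}. More recently, the six-vertex height function has been shown to converge to the Gaussian free field \cite{DKLM,O1,ADHLM}, and a proof of convergence to Schramm--Loewner evolution (SLE) has been given for random-cluster interfaces with $1\le Q\le4$ \cite{O2}. These results concern the six-vertex model and its relatives. They do not apply to the models of \cite{IC} with $c>1$.

In this paper we prove a convergence theorem which is not tied to a particular model. Apart from \eqref{holo}, its main hypotheses are the Yang--Baxter equation, unitarity, and the absence of zeros of one explicit function in a strip. It shows that the model is critical, that the parafermion has a non-zero holomorphic limit, and that the rhombic embedding is the one in which this limit is holomorphic. We use no Bethe ansatz and no crossing estimates.

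The mechanism is as follows. Insert the current on an edge of direction $\alpha$, and let $\alpha$ be complex. On states of low energy the result is essentially an odd Laurent series in $\zeta=e^{i\alpha}$. The term in $\zeta$ is the $dz$ component of the current, and the term in $\zeta^{-1}$ is the unwanted $d\bar z$ component. Unitarity bounds the whole series by $|\zeta|^{1-\sigma}$, where $\sigma<1$ is the spin. This bound is small for small $\zeta$, and so it suppresses the unwanted component.

The closest earlier work is \cite{O1}. It treats the height current of the six-vertex model by means of marked commuting rows, whose spectral values are inner functions of the angle, and of their covariance under imaginary shifts. There this structure is derived from the Bethe ansatz. We obtain it instead from reflection positivity \cite{FILS} and the inversion relation \cite{St}. The ideas of Z-invariance and of lattice boosts go back to \cite{Ba,Th}.

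The result has limits which should be stated at once. For loop models, unitarity requires $n=2\cos(\pi/h)$ or $n=2$, so generic $n$ is not covered. We work in the whole plane, in a state constructed below, and we do not prove that this state is unique. We do not prove convergence of the curves.

The paper is arranged as follows. Section~\ref{s:models} defines the models and states the theorem. Section~\ref{s:T} studies the transfer matrices, and Section~\ref{s:limit} takes the scaling limit. Sections~\ref{s:potts}--\ref{s:C2} apply the theorem to the three families of \cite{IC}.

\section{The lattice models and their parafermions}\label{s:models}

We follow the formulation of \cite{Fe}. Fix a unitary braided tensor category with duals and simple unit $\one$. Thus diagrams of strands and boxes are invariant under ribbon isotopy, the adjoint $\dagger$ reflects a diagram, crossings are unitary, and each $\End(Y)$ is a finite-dimensional $C^*$-algebra with a faithful trace. The reader may keep in mind Temperley--Lieb diagrams with loop weight $2\cos(\pi/h)$, modulo null vectors \cite{Tu}.

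Each edge of the lattice is crossed by an unoriented strand $X$, not necessarily simple. We write $\cup:\one\to X\otimes X$ for its standard self-duality, $\cap=\cup^\dagger$, $d=\cap\cup$ and $e=\cup\cap$. Identity factors are often omitted.

A rhombus of angle $\alpha$ has a weight $R(\alpha)\in\End(X\otimes X)$. It maps the two lower sides, of directions $(0,\alpha)$, to the two upper sides, of directions $(\alpha,0)$. We assume the following.
\begin{enumerate}[(i)]
\item $R(\alpha)$ is a finite sum of terms $R_\nu e^{i\nu\alpha}$ with $\nu$ real. Moreover $R(0)=1$, $R(\alpha)^\dagger=R(\bar\alpha)$, and $R(\pi-\alpha)$ is $R(\alpha)$ rotated by a quarter turn. In particular $R(\pi)=e$.
\item $R_1(\alpha)R_2(\alpha+\beta)R_1(\beta)=R_2(\beta)R_1(\alpha+\beta)R_2(\alpha)$, where $R_j$ acts on strands $j,j+1$. Also $R(\alpha)R(-\alpha)=\rho(\alpha)$ is a scalar.
\item $\rho(\alpha)\ne0$ for $|\re\alpha|<\pi$.
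\end{enumerate}
Since $R(\alpha)$ is Hermitian and invertible for real $\alpha\in[0,\pi)$, it is positive definite there.

A \emph{parafermion} is a morphism $\psi:X\to a\otimes X$, where $\Hom(\one,a)=0$ and $\psi^\dagger\psi$ is invertible. The strand $a$ is its tail. On $X\otimes X$, let $\psi_1$ and $\psi_2$ denote $\psi$ acting on the first and second strand, with the tail carried to the left over any strand in its way. The parafermion is \emph{discretely holomorphic with spin} $\sigma=1-t$, where $0<t<1$, if
\begin{equation}\label{DH}
R(\alpha)\,(\psi_1+e^{it\alpha}\psi_2)=(e^{it\alpha}\psi_1+\psi_2)\,R(\alpha)\qquad\text{for all }\alpha .
\end{equation}
This is \eqref{holo} for the observable $F=e^{-i\sigma\alpha}\psi$ on an edge with $\delta z=e^{i\alpha}$. At $\alpha=\pi$, multiplying \eqref{DH} on the left by $\cap$ and using $\Hom(\one,a)=0$ gives
\begin{equation}\label{back}
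\cap\,(\psi_1+e^{i\pi t}\psi_2)=0 .
\end{equation}

Let $S=\{0\le\re\alpha\le\pi\}$ be the physical strip. The letters $c,C$ denote positive constants. We first normalise the weights.

\begin{lemma}\label{l:norm}
After division by a zero-free scalar function, $R$ is bounded and analytic for $-1\le\re\alpha\le\pi+1$, and it keeps the identities in {\rm(i)} and its positivity on $[0,\pi)$. Its inverse is bounded on $\re\alpha=\pi/2$, and for $|\re\alpha|\le1$,
\begin{equation}\label{norm}
R(\alpha)R(-\alpha)=1,\qquad \|R(\alpha)\|\le1+C|\re\alpha|\,e^{-c|\im\alpha|}.
\end{equation}
\end{lemma}

\begin{proof}
For real $\lambda$ we have $R(i\lambda)^\dagger R(i\lambda)=\rho(i\lambda)>0$. If $\nu$ is the largest frequency, it follows that $R_{\pm\nu}$ are multiples of unitaries, and that $\frac12\log\rho(i\lambda)=\nu|\lambda|+\text{const}+O(e^{-c|\lambda|})$.

Let $f$ be analytic in $S$ and real on the real axis, with $\re f$ the Poisson integral of these values on both edges. Then $f(\pi-\alpha)=f(\alpha)$ and $f(0)=0$. On the imaginary axis $f(\alpha)+f(-\alpha)=\log\rho(\alpha)$. By (iii), these relations continue $f$ to $-\pi<\re\alpha<2\pi$.

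The Poisson kernel of the strip decays exponentially, so $f'\to\mp i\nu$ exponentially fast as $\im\alpha\to\pm\infty$. Hence $e^{-f}R$ tends exponentially fast to unitary limits, uniformly for $-2\le\re\alpha\le\pi+2$. It is unitary on the imaginary axis, and Cauchy's estimate for its derivative gives \eqref{norm}.
\end{proof}

From now on $R$ is normalised in this way.

We next define the lattice. Let $K=m!$, with $m$ large. Take $N=2K(2K^2+1)$ columns with imaginary rapidities $i\lambda_1,\dots,i\lambda_N$, where each value $\lambda=j/K$ with $|j|\le K^2$ occurs $2K$ times. Put $Y=X^{\otimes N}$. A row of rhombi is the morphism
\[
L(\alpha)=R_1(\alpha-i\lambda_1)\cdots R_N(\alpha-i\lambda_N):\ Y\otimes X\to X\otimes Y .
\]
As in \cite{GPPR}, we close the row into a ring by the crossing $b:X\otimes Y\to Y\otimes X$, in which $X$ passes underneath, followed by the partial trace over $X$:
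\[
T_K(\alpha)=\tr\,[\,bL(\alpha)],\qquad
J_K(\alpha)=e^{it\alpha}\tr\,[\,b\,(\psi\otimes1)L(\alpha)] .
\]
The ends of the rows form the \emph{seam} of a cylinder, and $J_K$ inserts $F\,\delta z$ on the seam. These operators act on the Hilbert space $\mathcal H_K=\bigoplus_{p\ge0}\Hom(\one,a^{\otimes p}\otimes Y)$, with $J_K$ raising $p$ by one.

By the Yang--Baxter equation, exchanging two neighbouring columns conjugates $T_K$ and $J_K$ by the same unitary. We may therefore reorder the columns at will.

For $s\in\Sigma_K=K^{-1}\mathbb Z\cap[-K/2,K/2]$, put
\[
T_K^s(\alpha)=T_K(\alpha+is),\qquad J_K^s(\alpha)=e^{ts}J_K(\alpha+is).
\]
Place $K$ of the columns with $\lambda_j=s$ on each side of the seam. Within distance $K$ of the seam, $T_K^s(\alpha)$ is then an ordinary row of rhombi of angle $\alpha$. The other columns are part of a distant boundary condition. Since $R(0)=1$ and $R(\pi)=e$, the rows with $\alpha=0$ and $\alpha=\pi$ move the seam one step to the right and to the left. Thus a product of rows with angles $\alpha_j\in[0,\pi]$ describes a lattice path with steps $e^{i\alpha_j}$, along which the parafermions are inserted.

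At both ends of the cylinder we put a unit vector $\Omega_K\in\Hom(\one,Y)$, which is a common eigenvector of all the rows and is chosen in Lemma~\ref{l:vac}. Its eigenvalues tend to $1$, so no further normalisation is needed. Let $W$ be a product of factors $T(\alpha)$, $J(\alpha)$ and $J^*(\alpha)=J(\pi-\bar\alpha)^\dagger$; the last inserts the conjugate parafermion, which absorbs a tail. We define
\begin{equation}\label{state}
\langle W\rangle=\lim_K\frac1{|\Sigma_K|}\sum_{s\in\Sigma_K}(1\otimes\Omega_K^\dagger)\,W_K^s\,\Omega_K\ \in\ \Hom(\one,a^{\otimes p}).
\end{equation}
Here $p$ is the number of open tails, and the limit is taken along a fixed free ultrafilter. These are correlation functions in a translation-invariant infinite-volume state. The components of the vector \eqref{state} correspond to the ways of joining the tails.

Finally, let
\[
\Psi(\alpha,\beta)=\tfrac12e^{-i\alpha}\big[T(\beta)J(\alpha)+J(\alpha)T(\beta)\big].
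\]
This is the mean of $F$ over the two sides of direction $\alpha$ of the plaquette spanned by $e^{i\alpha}$ and $e^{i\beta}$. Define $\Psi^*$ in the same way from $J^*$.

\begin{theorem}
Assume {\rm(i)--(iii)}, and let $\psi$ be discretely holomorphic with spin $\sigma=1-t\in(0,1)$. Fix $k\ge2$, and for each $j\le k$ choose the type $\Psi$ or $\Psi^*$. There is a holomorphic function $G$ on $\mathcal D=\{\im z_1<\dots<\im z_k\}$ with the following properties.
\begin{enumerate}[\rm(a)]
\item Let $\Psi_j$ be an observable of the chosen type, with any two angles in $[0,\pi]$. Let $U_j$ be a product of at most $M/\delta$ rows $T(\alpha)$ with angles in $[0,\pi]$, and put $z_{j+1}-z_j=\delta\sum e^{i\alpha}$, the sum being over these rows. Then, as $\delta\to0$,
\[
\delta^{-k\sigma}\langle\Psi_kU_{k-1}\cdots U_1\Psi_1\rangle=G(z_1,\dots,z_k)+O\big(\delta^{\min(t,1/2)}\big).
\]
The error is uniform in all the angles, for fixed $M$ and for $z$ in a compact subset of $\mathcal D$.
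\item $G$ is translation invariant, and $G(rz)=r^{-k\sigma}G(z)$ for $r>0$.
\item For $\langle\Psi^*U\Psi\rangle$ the limit is $G=C_\psi\,(z_2-z_1)^{-2\sigma}$, with $C_\psi\ne0$.
\end{enumerate}
\end{theorem}

In particular, $\Psi(\alpha,\beta)$ and $\Psi(\beta,\alpha)$ have the same limit. This is the missing half of the Cauchy--Riemann equations. The limit is also the same on all lattices made of rows of rhombi, whatever their angles.

\section{The transfer matrices}\label{s:T}

We begin with the relations which hold in finite volume.

\begin{lemma}\label{l:alg}
On $S$ we have $\|T_K(\alpha)\|\le C$ and $\|J_K(\alpha)\|\le C|e^{it\alpha}|$, uniformly in $K$. Moreover, $T=T_K$ and $J=J_K$ satisfy
\begin{equation}\label{alg}
T(\alpha)^\dagger=T(\pi-\bar\alpha),\qquad [T(\alpha),T(\beta)]=0,\qquad [T(\alpha),J(\beta)]=[T(\beta),J(\alpha)].
\end{equation}
\end{lemma}

\begin{proof}
For $\re\alpha=0$, $L(\alpha)$ is unitary. By crossing symmetry, $L(\alpha)$ is also a product of the $R(\pi-\alpha+i\lambda_j)$ with two legs bent by a cup and a cap. So $\|L(\alpha)\|\le d$ for $\re\alpha=\pi$. The three-lines theorem gives $\|L\|\le d$ on $S$, and both bounds follow.

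Reflecting a row in a horizontal line replaces each weight $R(u)$ by $R(\pi-\bar u)$ and puts the closing strand on the other side of the row. Sliding this strand back underneath creates two opposite curls, which cancel. This proves the first identity.

Put $L(\alpha,\beta)=(1\otimes L(\beta))(L(\alpha)\otimes1)$. Slide the closing strand of the lower row underneath the upper row. With $b$ and $\tr$ now acting on two strands, this gives
\begin{equation}\label{two}
\begin{aligned}
T(\beta)T(\alpha)&=\tr\,[\,bL(\alpha,\beta)],\\
T(\beta)J(\alpha)+J(\beta)T(\alpha)&=\tr\,[\,b\,(e^{it\alpha}\psi_1+e^{it\beta}\psi_2)L(\alpha,\beta)].
\end{aligned}
\end{equation}
The Yang--Baxter equation gives
\begin{equation}\label{RLL}
R(\beta-\alpha)L(\alpha,\beta)=L(\beta,\alpha)R(\beta-\alpha).
\end{equation}
Using \eqref{DH}, we can carry $R(\beta-\alpha)$ once around the ring. Hence both expressions in \eqref{two} are symmetric in $\alpha$ and $\beta$. This holds first for small $\beta-\alpha$, where $R$ is invertible, and then everywhere by analyticity.
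\end{proof}

The distant columns make the inversion relation valid along the edges of the strip.

\begin{lemma}\label{l:inv}
There is $c_0>0$ such that, for $|\re\alpha|\le c_0$ and $|\im\alpha|\le K-1$,
\begin{align*}
\|T_K(\alpha+\pi)T_K(\alpha)-1\|&\le Ce^{-cK^2},\\
\|T_K(\alpha+\pi)J_K(\alpha)+J_K(\alpha+\pi)T_K(\alpha)\|&\le Ce^{-cK^2}|e^{it\alpha}| .
\end{align*}
\end{lemma}

\begin{proof}
The double row $L(\alpha,\alpha+\pi)$ is a product of factors $A(u)=R_2(u+\pi)R_1(u)$, with $u=\alpha-i\lambda_j$. Each factor carries the pair of row strands across one column. Crossing symmetry and \eqref{norm} give
\begin{equation}\label{cap}
(\cap\otimes1)A(u)=(1\otimes\cap)R_1(-u)R_1(u)=1\otimes\cap .
\end{equation}
Let $\Pi=1-e/d$, acting on the pair of row strands. By \eqref{cap}, $A(u)\Pi=\Pi A(u)\Pi$. Since $A(0)\Pi=(1\otimes e)\Pi=0$, we have $\|A(u)\Pi\|\le\frac12$ for $|u|\le2r$, with some fixed $r\in(0,1)$.

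Take $c_0\le r$. At least $rK^2$ columns have $|\im u|\le r$; order the columns so that these act first. The other columns form a product of two partial rows. Treat the upper one by crossing symmetry, as in Lemma~\ref{l:alg}. By \eqref{norm}, this product has norm at most
\[
d\prod\|R(u)\|\,\|R(-u)\|\le d\,e^{Cc_0K^2}.
\]
Therefore $\|L(\alpha,\alpha+\pi)\Pi\|\le d\,e^{Cc_0K^2}2^{-rK^2}$, which is at most $Ce^{-cK^2}$ if $c_0$ is small.

Up to this error, we may insert $e/d$ in the traces \eqref{two} with $\beta=\alpha+\pi$. The cap slides around the ring and through $b$. In the first trace it passes through every column by \eqref{cap} and closes against the cup, giving $1$. In the second trace it gives $0$, by \eqref{back}.
\end{proof}

The $T_K(\alpha)$ are commuting normal operators. A common eigenvector defines an analytic \emph{eigenvalue function} $\Lambda(\alpha)$, which satisfies $\Lambda(\pi-\bar\alpha)=\overline{\Lambda(\alpha)}$. By Lemma~\ref{l:inv}, $|\Lambda|=1+o(1)$ on the edges of $S$ for $|\im\alpha|\le K-1$. Since $|\Lambda|\le C$ on all of $S$, the Poisson inequality for $\log|\Lambda|$ gives
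\begin{equation}\label{contr}
|\Lambda(\alpha)|\le1+o(1)\qquad(\alpha\in S,\ |\im\alpha|\le3K/4),
\end{equation}
uniformly over the eigenvectors. Reflection positivity supplies an eigenvector which saturates this bound.

\begin{lemma}\label{l:vac}
There is a common unit eigenvector $\Omega_K\in\Hom(\one,Y)$ whose eigenvalue function is positive on $\re\alpha=\pi/2$ and satisfies $|\Lambda(\alpha)|=1+o(1)$, uniformly for $\alpha\in S$ with $|\im\alpha|\le3K/4$.
\end{lemma}

\begin{proof}
Order the columns symmetrically about the middle of the row, and put $Z=X^{\otimes N/2}$. Bending legs identifies $\Hom(\one,Z\otimes Z)$ with $\End(Z)$. The antilinear reflection in the central vertical line takes the left half of a row $\alpha$ to the right half of a row $\pi-\bar\alpha$.

Suppose first that $\re\alpha=\pi/2$. The ring is then its own mirror image, and the mirror cuts it twice. Hence it acts on $B\in\End(Z)$ by
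\[
B\mapsto\tr_{X^{\otimes2}}(HBH^\dagger),\qquad H=(bL_Z(\alpha)\otimes1)(1\otimes\cup),
\]
where $L_Z$ is the left half of the row. By Lemma~\ref{l:norm}, $H^\dagger H\ge c^N$. So these commuting maps preserve the non-zero positive elements of $\End(Z)$.

They have a common positive eigenvector. To see this, take a minimal common invariant subspace which contains a non-zero positive element. By Brouwer's theorem, each map has a positive eigenvector in this subspace. By minimality, the corresponding eigenspace is the whole subspace. Let $\Omega_K$ correspond to such an eigenvector $B$. By analyticity it is an eigenvector for every $\alpha$. Taking traces gives $\Lambda\ge c^N$ on the central line.

Next let $0<\re\alpha\le\pi/2$ and $\alpha'=\pi-\bar\alpha$. Use \eqref{RLL} to exchange the two rows in the right half of $L(\alpha,\alpha')$. The two halves become mirror images, with $R(\alpha'-\alpha)^{-1}$ inserted at one cut and $R(\alpha'-\alpha)$ at the other. Thus $T_K(\alpha')T_K(\alpha)$ acts by
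\[
B\mapsto\tr_{X^{\otimes4}}\big[(1\otimes Q)H_2BH_2^\dagger\big].
\]
Here $H_2$ is defined like $H$, with two rows, and $Q$ is the tensor product of the two insertions. The operator $Q$ is positive definite, because $\alpha'-\alpha=\pi-2\re\alpha\in[0,\pi)$. So is $H_2^\dagger H_2$, because all the weights are invertible by (iii). The image of $B$ therefore has positive trace, and $|\Lambda(\alpha)|^2>0$. We conclude that $\Lambda$ has no zeros inside $S$.

The function $\log(C/|\Lambda|)$ is thus positive and harmonic. Write it as $h_1+h_2$, where $h_1$ is the Poisson integral of its boundary values on $|\im\alpha|\le K-1$. Then $h_1=\log C+o(1)$ for $|\im\alpha|\le3K/4$.

The remainder $h_2$ is non-negative, vanishes on that part of the boundary, and is at most $CN$ on the central line. By the boundary Harnack inequality, $h_2\le CN$ on $|\im\alpha|=K-2$. Harmonic measure decays exponentially along the strip, so $h_2\le CNe^{-K/4}\to0$ for $|\im\alpha|\le3K/4$.
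\end{proof}

Let $\mathcal I$ be the set of functions $\Lambda$, analytic for $-c_0<\re\alpha<\pi+c_0$, such that
\[
|\Lambda|\le1\text{ on }S,\qquad \Lambda(\pi-\bar\alpha)=\overline{\Lambda(\alpha)},\qquad
\Lambda(\alpha)\Lambda(\alpha+\pi)=1\text{ for }|\re\alpha|<c_0 .
\]
This set is invariant under vertical translations and under $\Lambda\mapsto-\Lambda$.

\begin{lemma}\label{l:comp}
Let $\Lambda_K$ be eigenvalue functions of $T_K^{s_K}$, where $s_K\in\Sigma_K$, and suppose that they converge inside $S$ to a function which is not identically zero. Then they converge locally uniformly in $-c_0<\re\alpha<\pi+c_0$, and the limit belongs to $\mathcal I$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:inv}, on any bounded part of $|\re\alpha|<c_0$ the function $u_K=-\log|\Lambda_K|$ is eventually harmonic, and $u_K(-\bar\alpha)=-u_K(\alpha)+o(1)$. By \eqref{contr}, $u_K\ge-o(1)$ for $\re\alpha\ge0$. By Hurwitz's theorem, $u_K$ stays bounded at each point with $0<\re\alpha<c_0$.

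The Poisson formula in a half-disc, applied to the odd part of $u_K$, now bounds $u_K$ locally in $|\re\alpha|<c_0$. The other edge follows by symmetry. Vitali's theorem gives the convergence, and the defining relations of $\mathcal I$ pass to the limit.
\end{proof}

We now pass to infinite volume. Let $\mathcal H$ be the ultraproduct of the Hilbert spaces $\bigoplus_{s\in\Sigma_K}\mathcal H_K$. For $\alpha\in S$, the operators $\bigoplus_sT_K^s(\alpha)$ and $\bigoplus_sJ_K^s(\alpha)$ define bounded operators $T(\alpha)$ and $J(\alpha)$ on $\mathcal H$. Let $\Omega$ be the limit of $|\Sigma_K|^{-1/2}\bigoplus_s\Omega_K$, and let $\iota f=f\otimes\Omega$ for $f\in\Hom(\one,a^{\otimes p})$. Then $\langle W\rangle=\iota^\dagger W\Omega$.

\begin{proposition}\label{p:inf}
These operators satisfy \eqref{alg} and the following.
\begin{enumerate}[\rm(a)]
\item $\|T(\alpha)\|\le1$, $\|J(\alpha)\|\le C|e^{it\alpha}|$ and $T(\alpha)\iota=\iota$.
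\item For imaginary $\alpha$, $T(\alpha+\pi)T(\alpha)=1$ and $T(\alpha+\pi)J(\alpha)+J(\alpha+\pi)T(\alpha)=0$.
\item The joint spectrum of the $T(\alpha)$ with $0<\re\alpha<\pi$ is contained in $\mathcal I\cup\{0\}$.
\item Let $E$ be the spectral projection on $|T(\pi/2)|>\frac12$. Then $ET(\alpha)$ and $EJ(\alpha)E$ are norm continuous on $S$ and analytic inside it.
\item For rational $\lambda$, adding $i\lambda$ to all the angles in $\langle W\rangle$ multiplies it by $e^{-kt\lambda}$, where $k$ is the number of factors $J$ or $J^*$.
\item $J(0)\Omega\ne0$.
\end{enumerate}
Equation \eqref{alg} and parts {\rm(a), (b), (d)} also hold with $J^*$ in place of $J$.
\end{proposition}

\begin{proof}
Equation \eqref{alg}, the bounds in (a), and (b) follow from Lemmas~\ref{l:alg} and~\ref{l:inv} and from \eqref{contr}. By Lemmas~\ref{l:vac} and~\ref{l:comp}, every limit of vacuum eigenvalue functions is a positive constant of modulus one. Hence $T(\alpha)\iota=\iota$ on all of $S$.

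If $\Lambda$ is in the joint spectrum, no finite sum $\sum_j|T(\alpha_j)-\Lambda(\alpha_j)|^2$ is invertible. The corresponding finite-volume operators must therefore have small eigenvalues. So $\Lambda$ is a limit of eigenvalue functions, and Lemma~\ref{l:comp} gives (c).

Let $E_K^s$ be the spectral projection on $|T_K^s(\pi/2)|\ge\frac12$. By Lemma~\ref{l:comp}, the restriction of $T_K^s$ to its range is locally bounded in the wider strip, uniformly in $s$ and in large $K$. Near the edges of $S$, so is its inverse. The second identity of Lemma~\ref{l:inv} then bounds $E_K^sJ_K^sE_K^s$ just outside $S$ in terms of its values inside. Cauchy's estimate gives (d), since $E$ is dominated by the limit of these projections.

For (e), note that $\lambda\in K^{-1}\mathbb Z$ for large $K$. Apart from the stated factor, the shift just replaces $s$ by $s+\lambda$ in \eqref{state}. This changes a vanishing fraction of the terms, and the terms are bounded.

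For (f), put a column with $\lambda_j=s$ first. Then $J_K^s(0)=T_K^s(0)(\psi\otimes1)$. The first factor is unitary in the limit, and $\psi^\dagger\psi\ge c$.

The statements about $J^*$ follow by taking adjoints.
\end{proof}

\section{The scaling limit}\label{s:limit}

We need two estimates on the functions in $\mathcal I$.

\begin{lemma}\label{l:SP}
For $\Lambda\in\mathcal I$ and $\alpha\in S$,
\begin{equation}\label{damp}
1-|\Lambda(\alpha)|\ge c\,\big(1-|\Lambda(\pi/2)|\big)\,e^{-|\im\alpha|}\sin(\re\alpha).
\end{equation}
Moreover, there is $\varepsilon\in(0,\frac14)$ with the following property. If $\xi\ge1$ and $\Lambda(\pi/2)\ge1-\varepsilon/\xi$, then $|\Lambda-1|\le\frac14$ on $S_\xi=\{\alpha\in S:|\im\alpha|\le\log\xi\}$.
\end{lemma}

\begin{proof}
The hyperbolic distance $\ell$ from $\pi/2$ to $\alpha$ in the strip satisfies $\cosh\ell=\cosh(\im\alpha)/\sin(\re\alpha)$. The Schwarz--Pick lemma gives \eqref{damp}.

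Under the second hypothesis, the same lemma gives $|1-\Lambda(\alpha)|\le Ce^{\ell}\varepsilon/\xi$. This is at most $C\varepsilon$ on the part of $S_\xi$ at distance at least $c_0/2$ from the edges. On $|\re\alpha|<c_0$, the function $-\log|\Lambda|$ is harmonic, zero on the imaginary axis and non-negative to its right. By the boundary Harnack inequality, its gradient is at most $C\varepsilon$ on $S_\xi\cap\{\re\alpha\le c_0/2\}$. The other edge is symmetric. Thus $|1-\Lambda|\le C\varepsilon$ on all of $S_\xi$.
\end{proof}

Let $E^\pm$ be the spectral projections of $T(\pi/2)$ on $\pm[1-\varepsilon/\xi,1]$. They select the states which propagate over a distance of order $\xi$. The next proposition is the missing half of the Cauchy--Riemann equations, in operator form. Put $\mu=\min(2t,1)$.

\begin{proposition}\label{p:low}
For large $\xi$ there are operators $\Phi,P,\bar P$ on $E^+\mathcal H$ with the following properties. The operators $P$ and $\bar P$ are Hermitian, commute, annihilate the range of $\iota$, and are bounded below by $-C\xi^{-2}$. Further,
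\begin{equation}\label{chiral}
\|\Phi\|\le C\xi^{-\sigma},\qquad \|[\bar P,\Phi]\|\le C\xi^{-\sigma-1-2t}.
\end{equation}
For $\alpha,\beta\in S$ with imaginary parts in $[-1,1]$, we have $T(\alpha)=e^{\Theta(\alpha)}$ on $E^+\mathcal H$, where the $\Theta(\alpha)$ commute with one another and with $P,\bar P$, and
\begin{align}
\Theta(\alpha)&=ie^{i\alpha}P-ie^{-i\alpha}\bar P+O(\xi^{-3}),\label{Texp}\\
E^+\Psi(\alpha,\beta)E^+&=\Phi+O(\xi^{-\sigma-\mu}),\label{Pexp}\\
\|E^-\Psi(\alpha,\beta)E^-\|&\le C\xi^{-\sigma},\qquad
\|E^\mp\Psi(\alpha,\beta)E^\pm\|\le C\xi^{-\sigma-2t}.\label{mixed}
\end{align}
The same holds for $\Psi^*$, with the same $P,\bar P$ and another operator $\Phi^*$.
\end{proposition}

\begin{proof}
Compress all operators to $E^+\mathcal H$, and consider, for $\alpha\in S_\xi$,
\[
\mathbb T(\alpha)=\begin{pmatrix}T(\alpha)&J(\alpha)\\0&T(\alpha)\end{pmatrix},\qquad
\log\mathbb T(\alpha)=\begin{pmatrix}\Theta(\alpha)&D(\alpha)\\0&\Theta(\alpha)\end{pmatrix}.
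\]
By Lemma~\ref{l:SP} and Proposition~\ref{p:inf}(c),(d), we have $\|T(\alpha)-1\|\le\frac14$. So the power series for the logarithm converges, with $\|\Theta\|\le1$ and $\|D(\alpha)\|\le C|e^{it\alpha}|$.

By \eqref{alg}, the matrices $\mathbb T(\alpha)$ commute. By Proposition~\ref{p:inf}(b), $\mathbb T(\alpha+\pi)=\mathbb T(\alpha)^{-1}$ for imaginary $\alpha$. Morera's theorem therefore extends $\Theta$ and $D$ to odd analytic functions of $\zeta=e^{i\alpha}$ on the annulus $\xi^{-1}<|\zeta|<\xi$, with $\|D\|\le C|\zeta|^t$. Cauchy's estimate on the two boundary circles bounds their Laurent coefficients:
\begin{equation}\label{laurent}
\|\Theta_{\pm j}\|\le\xi^{-j},\qquad \|D_j\|\le C\xi^{t-j},\qquad \|D_{-j}\|\le C\xi^{-t-j}\qquad(j=1,3,5,\dots).
\end{equation}

Set $P=-i\Theta_1$, $\bar P=i\Theta_{-1}$ and $\Phi=D_1$. This gives \eqref{Texp} and the bound on $\Phi$. Since $\Theta\iota=0$, we have $P\iota=\bar P\iota=0$. On the positive imaginary $\zeta$ axis, $\Theta$ is Hermitian and non-positive. Hence $P$ and $\bar P$ are Hermitian. At $\zeta=i\xi^{1/2}$ we obtain $-\xi^{1/2}P+O(\xi^{-3/2})\le0$, so $P\ge-C\xi^{-2}$. The point $\zeta=i\xi^{-1/2}$ gives the same bound for $\bar P$.

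The logarithms commute, so $[\Theta(\alpha),D(\beta)]=[\Theta(\beta),D(\alpha)]$. Comparing coefficients gives $[\Theta_{-1},D_1]=[\Theta_1,D_{-1}]$. With \eqref{laurent}, this proves the second bound in \eqref{chiral}.

For $|\im\alpha|\le1$,
\[
J(\alpha)=\int_0^1e^{r\Theta}De^{(1-r)\Theta}\,dr=e^{i\alpha}\Phi+O(\xi^{t-2}+\xi^{-t-1}).
\]
Since $T(\beta)=1+O(\xi^{-1})$, this proves \eqref{Pexp}. The same argument applies to $-\mathbb T$ on $E^-\mathcal H$. It gives the first bound in \eqref{mixed}, and $T(\beta)=-1+O(\xi^{-1})$ on that space.

Finally, let $B=E^\mp J(\alpha)E^\pm$ and $\beta_0=\pi/2+i\log\xi$. Since $\|(T(\beta_0)\mp1)E^\pm\|\le\frac14$, equation \eqref{alg} gives
\[
\tfrac32\|B\|\le\|[T(\beta_0),B]\|\le2\|J(\beta_0)\|\le C\xi^{-t}.
\]
In $T(\beta)B+BT(\beta)$ the two leading terms cancel. What remains is $O(\xi^{-t-1})=O(\xi^{-\sigma-2t})$.
\end{proof}

\begin{proof}[Proof of the Theorem]
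\emph{Holomorphic approximation.} Put $\theta=\mu/(2k+4)$ and $\xi=\delta^{\theta-1}$. In this step we allow all the angles to have imaginary parts in $[-1,1]$, and we define $z$ by the same formula as in (a).

Since $z$ lies in a compact subset of $\mathcal D$, the rows of each $U_j$ satisfy $\sum\sin(\re\alpha)\ge c/\delta$. By \eqref{damp},
\[
\|U_j(1-E^+-E^-)\|\le\exp(-c\delta^{-\theta}).
\]
We may therefore insert $E^++E^-$ between consecutive observables. The range of $\iota$ lies in $E^+\mathcal H$. So every term containing $E^-$ involves a change of sign, and by \eqref{mixed} it is $O(\xi^{-k\sigma-2t})$.

In the remaining term, use \eqref{Pexp} to replace each $\Psi_j$ by $\Phi_j\in\{\Phi,\Phi^*\}$. By \eqref{Texp}, on $E^+\mathcal H$,
\[
U_j=e^{iw_jP}e^{-iw_j'\bar P}+O(\delta^{-1}\xi^{-3}),\qquad w_j=\sum e^{i\alpha},\quad w_j'=\sum e^{-i\alpha}.
\]
These exponentials are uniformly bounded, because $\im w_j\ge0\ge\im w_j'$ and $P,\bar P\ge-C\xi^{-2}$. Move the exponentials of $\bar P$ to the right, where they act trivially on $\Omega$. By Duhamel's formula and \eqref{chiral}, each commutator with a $\Phi_j$ has norm $O(\delta^{-\theta}\xi^{-\sigma-2t})$. Collecting the errors, we find
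\begin{equation}\label{approx}
\delta^{-k\sigma}\langle\Psi_kU_{k-1}\cdots U_1\Psi_1\rangle=G_\delta(z)+O(\delta^{-(k+1)\theta}\xi^{-\mu})=G_\delta(z)+O(\delta^{\mu/2}),
\end{equation}
where
\[
G_\delta(z)=\delta^{-k\sigma}\,\iota^\dagger\,\Phi_k\,e^{i(z_k-z_{k-1})P/\delta}\cdots e^{i(z_2-z_1)P/\delta}\,\Phi_1\Omega .
\]
This function is holomorphic and does not depend on the angles. It is $O(\delta^{-k\theta})$ on compact subsets of $\mathcal D$. By Cauchy's estimate, changing $z$ by $O(\delta)$ changes $G_\delta$ by $O(\delta^{\mu/2})$.

\emph{Convergence.} Any $z$ in a compact subset of $\mathcal D$ can be realised up to $O(\delta)$ by $O(1/\delta)$ rows with real angles. Let $\delta\le\delta'\le2\delta$, and choose a rational $\lambda\in[0,1]$ within $\delta$ of $\log(\delta'/\delta)$.

Add $i\lambda$ to every angle. This multiplies each $w_j$ by $e^{-\lambda}$. It multiplies the correlation function by $e^{k\sigma\lambda}$, by Proposition~\ref{p:inf}(e) and the factor $e^{-i\alpha}$ in $\Psi$. Apply \eqref{approx} to the original product with mesh $\delta$, and to the shifted product with mesh $\delta'$. We obtain
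\[
G_{\delta'}(z)-G_\delta(z)=O(\delta^{\mu/2}).
\]
Summing over dyadic scales shows that $G_\delta=G+O(\delta^{\mu/2})$, locally uniformly, for a holomorphic function $G$. This proves (a).

Translation invariance is clear. Applying (a) to the same product with meshes $\delta$ and $r\delta$ gives the scaling law in (b).

\emph{Non-vanishing.} By (b), the two-point function has the form stated in (c). It remains to show that $C_\psi\neq0$. Put
\[
T_j=T(\pi/2+ij),\qquad v_j=J(\pi/2+ij)\Omega,\qquad v=J(0)\Omega,
\]
and let $\nu$ be the spectral measure of $v$ on $\mathcal I\cup\{0\}$.

This measure is not concentrated on $\Lambda\equiv1$. Otherwise we would have $v=E^+J(0)E^+\Omega=O(\xi^{-\sigma})$ for every $\xi$, contrary to Proposition~\ref{p:inf}(f).

Applying \eqref{alg} to $\Omega$ gives
\begin{equation}\label{coc}
(1-T_j)v=(1-T(0))v_j .
\end{equation}
The right-hand side is $O(e^{-tj})$. Hence $\Lambda_j=\Lambda(\pi/2+ij)$ tends to $1$ as $j\to\infty$, for $\nu$-almost every $\Lambda$. For such $\Lambda$, Lemma~\ref{l:SP} applied to its translates gives $|\Lambda-1|\le\frac14$ for all large $\im\alpha$. Then $\log\Lambda$ is a bounded odd analytic function of $\zeta$ near $0$, and so $1-\Lambda_j=O(e^{-j})$. If $\Lambda\not\equiv1$, then \eqref{damp} gives the opposite bound $1-\Lambda_j\ge c(\Lambda)e^{-j}$.

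Take $m=\lfloor e^j\rfloor$. We use in turn Proposition~\ref{p:inf}(e), equation \eqref{coc} and Fatou's lemma to obtain, for large $j$,
\[
\|T_0^m(1+T_0)v_0\|=e^{tj}\|T_j^m(1+T_j)v_j\|\ge\tfrac12e^{tj}\|T_j^m(1-T_j^2)v\|\ge c\,e^{(t-1)j}.
\]
The square of the left-hand side is $4|\langle\Psi^*T(\pi/2)^{2m}\Psi\rangle|$, with all angles equal to $\pi/2$. This correlation is therefore at least $c\,m^{-2\sigma}$ in modulus, and so $C_\psi\ne0$.
\end{proof}

\section{The self-dual Potts and six-vertex models}\label{s:potts}

In this and the next two sections, the weights are written up to the constant which makes $R(0)=1$. Hypothesis (i) holds by inspection and (ii) is classical, so we only need to check (iii) and \eqref{DH}. We write $V$ for the Temperley--Lieb strand with loop weight $n=2\cos(\pi/h)$, and we allow $h=\infty$ in Sections~\ref{s:On} and~\ref{s:C2}.

For the Potts model let $\sqrt Q=2\cos\gamma$, with $\gamma=\pi/h$ and $h\ge4$. Take $X=V$ and
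\[
R(\alpha)=\sin(\gamma-u)+e\sin u,\qquad u=\gamma\alpha/\pi .
\]
Then $\rho\propto\sin(\gamma-u)\sin(\gamma+u)$, so (iii) holds.

Let $a$ be the complement of $\one$ in $V\otimes V$. Let $\psi$ be $1\otimes\cup$, with the first two legs projected on $a$. Put $q=e^{i\gamma}$, and use the crossing $A+A^{-1}e$ with $A^2=-q^{-1}$. Expanding the crossings gives $\psi_2=\psi_1-q\,\psi_1e-q^{-1}e\psi_1$, and $e\psi_1e=0$. Equation \eqref{DH} reduces to
\[
q(1-e^{it\alpha})\sin(\gamma-u)=(e^{it\alpha}-q^2)\sin u,
\]
which holds for $t\alpha=2u$. The Theorem applies with $\sigma=1-2\gamma/\pi$, the spin found in \cite{RC,IC}.

For the six-vertex model take $\mathbb Z$-graded Hilbert spaces. Let $X$ have one state in each of the degrees $\pm1$, and $a$ one state in each of the degrees $\pm2$. The parafermion reverses an arrow. The crossing of degrees $j,j'$ is $\omega^{jj'}$, with $\omega^2=-e^{-i\gamma}$.

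With $u$ as above, the weights are $\sin(\gamma-u)$, $\sin u$ and $\sin\gamma$. For $t\alpha=u$, equation \eqref{DH} is the identity
\[
\sin(\gamma-u)=e^{-iu}\sin\gamma-e^{-i\gamma}\sin u
\]
together with its conjugate. The function $\rho$ is unchanged, so the Theorem applies for every $\gamma\in(0,\pi/2]$. The spin $\sigma=1-\gamma/\pi$ varies continuously and satisfies $\Delta=\cos\pi\sigma$, as in \cite{IC}.

\section{The $\On$ model on the square lattice}\label{s:On}

Let $X=\one\oplus V$ and $n=-2\cos2\eta$, and use the crossing $e^{i\eta}+e^{-i\eta}e$. An empty plaquette has weight $\tau$. A single strand has weight $u_1$ if it keeps its position and $v$ if it changes position. A lone cup or cap has weight $u_2$. Two strands have weight $w_1+w_2e$. The integrable weights \cite{Ni,WNS} can be written as
\begin{equation}\label{weights}
\begin{aligned}
u_1&=\sin\eta\,\sin t(\pi-\alpha), & u_2&=\sin\eta\,\sin t\alpha,\\
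w_1&=\sin(\eta+t\alpha)\sin t(\pi-\alpha),\qquad & w_2&=\sin(\eta+t(\pi-\alpha))\sin t\alpha,\\
v&=\sin t\alpha\,\sin t(\pi-\alpha), & \tau&=v+\sin\eta\,\sin\pi t,
\end{aligned}
\end{equation}
with $t=-\frac{3\eta}{2\pi}-\frac12$. These are the weights of \cite{IC} at $\varphi=-t\alpha$, up to a common factor and the immaterial sign of $(u_1,u_2)$.

Take $a=V$. On an occupied edge, $\psi$ diverts the strand into the tail. On an empty edge it is $-e^{i\pi t}\cup$. Thus $\psi^\dagger\psi$ has the eigenvalues $1$ and $n$.

Expand the crossings in \eqref{DH}, noting that a curl has the value $-e^{\pm3i\eta}=e^{\mp2i\pi t}$. The diagrams with one occupied side give
\begin{equation}\label{id1}
e^{it\alpha}(\tau-v)=u_1+e^{i\pi t}u_2,
\end{equation}
and those with three occupied sides give
\begin{equation}\label{id2}
w_1=e^{-it\alpha}u_1+e^{i\eta}v,\qquad w_2=e^{-it(\pi-\alpha)}u_2+e^{i\eta}v,
\end{equation}
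together with the conjugate equations for real $\alpha$. All of these follow from the addition formula for the sine.

The inversion factor is
\begin{equation}\label{rho}
\rho(\alpha)\propto\sin(\eta+t\alpha)\sin(\eta-t\alpha)\sin t(\pi+\alpha)\sin t(\pi-\alpha).
\end{equation}
So (iii) holds when $0<\pi t\le\operatorname{dist}(\eta,\pi\mathbb Z)$. Put
\[
\eta=-\frac\pi2\pm\frac{\pi}{2h},\qquad t=\frac14\mp\frac{3}{4h}.
\]
The condition holds for $h\ge4$ with the upper sign, and for $h\ge5$ with the lower sign. These are branches 3 and 4 of \cite{BN}, with predicted central charge $c=\frac32-\frac{6}{h(h\pm1)}$. On branches 1 and 2, hypothesis (iii) fails.

The Theorem shows that the parafermion has a holomorphic limit with conformal spin
\[
\sigma=\frac{3g'}4=h_{2,1}(g')+\frac12,\qquad g'=1\pm\frac1h,\qquad h_{2,1}(g)=\frac{3g-2}4 .
\]
This exceeds by $2$ the value $\frac{3\eta}{2\pi}-\frac12$ assigned to the observable in \cite{IC}. It is the weight of a one-leg operator multiplied by a Majorana fermion. This fits a product of a minimal model with an Ising model, although we do not prove that identification.

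\section{The $C_2^{(1)}$ model}\label{s:C2}

Take two independent copies of the Temperley--Lieb category, with black and grey strands $V_b$ and $V_g$, and with the crossing of Section~\ref{s:On} in each copy. Let $X=V_b\oplus V_g$.

Two strands of different colours have weight $u_1$ if they keep their positions and $v$ if they are exchanged. A cap of one colour followed by a cup of the other has weight $u_2$. Two strands of the same colour have weight $w_1+w_2e$. The integrable weights of \cite{WN,IC} are again given by \eqref{weights}, without $\tau$, and now with $t=2-3\eta/\pi$.

Take $a=V_b\otimes V_g$. The parafermion diverts the incoming strand into the tail and creates a cup of the other colour. This is the colour-changing defect of \cite{IC}, and $\psi^\dagger\psi=n$. A curl now has the value $-e^{\mp i\pi t}$, and \eqref{DH} reduces to \eqref{id2} and its conjugates.

The inversion factor is still \eqref{rho}. For $\eta=\frac\pi2+\frac\pi{2h}$ we have $t=\frac12-\frac3{2h}$, so (iii) holds for every $h\ge4$. The Theorem gives a holomorphic limit with
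\[
\sigma=\frac12+\frac3{2h}=2\,h_{2,1}(1+1/h).
\]
Each of the two legs of the defect thus carries the spin $(3\eta-\pi)/2\pi$ found in \cite{IC}.

\section{Summary}

We have shown that, in a general class of unitary integrable models, a discretely holomorphic parafermion has non-zero holomorphic correlation functions in the scaling limit. Its conformal spin is fixed by the linear equation \eqref{DH}. The correct embedding is the one in which the angle of the rhombus runs linearly from $0$ to $\pi$ as the spectral parameter runs from the identity to the crossing point.

Several questions remain. We have not identified the higher correlation functions with conformal blocks, nor treated domains with a boundary, as would be needed for SLE. Hypothesis (iii) serves to normalise the weights and to construct the vacuum, and it may be possible to weaken it. Unitarity is used throughout, and loop models with generic $n$ appear to need a different idea.

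\begin{thebibliography}{99}\small
\bibitem{RC} V. Riva and J. Cardy, Holomorphic parafermions in the Potts model and SLE, arXiv:cond-mat/0608496.
\bibitem{Sm} S. Smirnov, Ann. of Math. \textbf{172} (2010) 1435.
\bibitem{RaC} M. A. Rajabpour and J. Cardy, Discretely holomorphic parafermions in lattice $Z(N)$ models, arXiv:0708.3772.
\bibitem{IC} Y. Ikhlef and J. Cardy, Discretely holomorphic parafermions and integrable loop models, arXiv:0810.5037.
\bibitem{Ca} J. Cardy, Discrete holomorphicity at two-dimensional critical points, arXiv:0907.4070.
\bibitem{AB} I. T. Alam and M. T. Batchelor, Integrability as a consequence of discrete holomorphicity: loop models, arXiv:1402.0937.
\bibitem{BF} D. Bernard and G. Felder, Nucl. Phys. B \textbf{365} (1991) 98.
\bibitem{IWWZ} Y. Ikhlef, R. Weston, M. Wheeler and P. Zinn-Justin, Discrete holomorphicity and quantized affine algebras, arXiv:1302.4649.
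\bibitem{Fe} P. Fendley, Integrability and braided tensor categories, arXiv:2008.02292.
\bibitem{CS} D. Chelkak and S. Smirnov, Invent. Math. \textbf{189} (2012) 515.
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, arXiv:2603.06268.
\bibitem{O1} OpenAI, The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$, preprint (2026), github.com/openai/math.
\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, Conformal invariance of the six-vertex model's height function, arXiv:2610.07454.
\bibitem{O2} OpenAI, Conformal limits of critical square-lattice random-cluster interfaces, preprint (2026), github.com/openai/math.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. \textbf{62} (1978) 1.
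\bibitem{St} Yu. G. Stroganov, Phys. Lett. A \textbf{74} (1979) 116.
\bibitem{Ba} R. J. Baxter, Phil. Trans. R. Soc. A \textbf{289} (1978) 315.
\bibitem{Th} H. B. Thacker, Physica D \textbf{18} (1986) 348.
\bibitem{Tu} V. G. Turaev, \emph{Quantum Invariants of Knots and 3-Manifolds}, de Gruyter, 1994.
\bibitem{GPPR} H. Grosse, S. Pallua, P. Prester and E. Raschhofer, J. Phys. A \textbf{27} (1994) 4761.
\bibitem{Ni} B. Nienhuis, Int. J. Mod. Phys. B \textbf{4} (1990) 929.
\bibitem{WNS} S. O. Warnaar, B. Nienhuis and K. A. Seaton, Phys. Rev. Lett. \textbf{69} (1992) 710.
\bibitem{BN} H. W. J. Bl\"ote and B. Nienhuis, J. Phys. A \textbf{22} (1989) 1415.
\bibitem{WN} S. O. Warnaar and B. Nienhuis, J. Phys. A \textbf{26} (1993) 2301.
\end{thebibliography}

\end{document}
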